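\documentclass[11pt, a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{introA}{Theorem~\ref{mordell_lang}}
\newtheorem*{introB}{Corollary~\ref{existential}}
\newtheorem*{introC}{Corollary~\ref{factorisations}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sol}{Sol}

\title{On equations in finitely generated subgroups of free groups: a uniform Mordell--Lang theorem}
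\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a system of equations over a free group whose unknowns are required to lie in given finitely generated subgroups. We show that its solutions fall into a number of irreducible families that is bounded in terms of the ranks of the subgroups and the number of occurrences of unknowns. The bound does not depend on the coefficients, the generators of the subgroups or the ambient free group. This is an analogue of the uniform Mordell--Lang theorem. Bounds in terms of rank were previously known for intersections of subgroups and of their conjugates, by the Hanna Neumann inequality, the $w$-cycles theorem and a theorem of Linton. We deduce that any finite set defined from subgroups by an existential formula has cardinality bounded in terms of the formula and the ranks. For example, the number of ways to write an element as a product of elements of $k$ given subgroups is either infinite or bounded in terms of $k$ and their ranks.
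\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group, let $V\subset F^k$ be the set of solutions of a system of equations with coefficients in $F$, and let $A_1, \ldots, A_k<F$ be finitely generated subgroups. This article is about the set
\[
V\cap (A_1\times\cdots\times A_k).
\]
Two extreme cases have long histories.

In the first, the equations are very simple and the interest lies in the subgroups. The equation $x = y$ describes an intersection $A\cap B$. Howson \cite{howson} proved that this is finitely generated. Its rank is bounded in terms of $\rk(A)$ and $\rk(B)$ \cite{howson,hneumann}, the sharp bound being due to Friedman \cite{friedman} and Mineyev \cite{mineyev}. The equation $x = z^{-1}yz$ describes all the intersections $A\cap B^g$ at once. Walter Neumann \cite{wneumann} showed that these lie in finitely many conjugacy classes and suggested that their number might also be bounded in terms of the ranks. When $B$ is cyclic, this follows from the $w$-cycles theorem of Helfer--Wise \cite{helfer} and Louder--Wilton \cite{louder}. The general case was proved by Linton \cite{linton}.

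In the second, the equations are arbitrary and there are no subgroups. The structure of $V$ was determined by Razborov \cite{razborov}, Kharlampovich--Myasnikov \cite{km98} and Sela \cite{sela1}. A central step in the work on Tarski's problems is that the number of rigid solutions is bounded independently of the coefficients; see \cite[Theorem 2.5]{sela3} and \cite[Theorem 11]{km06}. This theory does not cover the first case, since non-cyclic proper subgroups of $F$ are not definable \cite{km13,ppst}.

When equations and subgroups are both arbitrary, the set of solutions can be described algorithmically \cite{dgh,cde}, but the descriptions grow with the lengths of the coefficients and generators. We show that there is nevertheless a bound in terms of rank, for every system of equations. The \emph{degree} of a system is the total number of occurrences of unknowns in it. The \emph{Zariski topology} on $F^k$ is the coarsest topology in which solution sets of equations are closed.

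\begin{introA}
For all $d$ and $r$ there is a constant $C = C(d, r)$ with the following property. Let $F$ be a free group, let $V\subset F^k$ be defined by a system of degree at most $d$, and let each of $A_1, \ldots, A_k$ be either $F$ or a subgroup of rank at most $r$. Then $V\cap (A_1\times\cdots\times A_k)$ is a union of at most $C$ families. In particular, its Zariski closure has at most $C$ irreducible components, and it is either infinite or has at most $C$ elements.
\end{introA}

A \emph{family} is a set which is irreducible in a strong sense; see Definition \ref{family}. The theorem should be compared with the uniform Mordell--Lang theorem of Gao, Ge and K\"uhne \cite{ggk}. That theorem covers the intersection of a subvariety of an abelian variety with a subgroup of finite rank by cosets contained in the subvariety, their number being bounded in terms of dimension, degree and rank.

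Our constant depends on the Makanin--Razborov diagrams of finitely many systems and we do not estimate it. Thus we do not recover the explicit bounds known for intersections.

\subsection{Counting solutions}

A family remains a family when we impose a condition that is open in the profinite topology, such as an inequation or non-membership of a finitely generated subgroup. Projections of families are also families. This gives a general principle for passing from finiteness to a bound in terms of rank.

\begin{introB}
Let $\varphi$ be an existential formula in the language of groups with constant symbols and unary predicates. For each $r$ there is a constant $C$ such that, whenever the constants are interpreted as elements of a free group and the predicates as subgroups of rank at most $r$, the set defined by $\varphi$ is infinite or has at most $C$ elements.
\end{introB}

The following special case is elementary for $k = 2$. To our knowledge it is new for every $k\geq 3$.

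\begin{introC}
Let $A_1, \ldots, A_k$ be subgroups of rank at most $r$ of a free group $F$. Each $g\in F$ has either infinitely many or at most $C(k, r)$ factorisations $g = a_1\cdots a_k$ with $a_i\in A_i$.
\end{introC}

The same principle holds if we count conjugacy classes of elements or of maximal cyclic subgroups; see Theorem \ref{counting}. In Corollary \ref{intersections} we explain how Linton's answer to Walter Neumann's question arises from a single equation of degree four. Examples \ref{rank_needed} and \ref{monoid} show that the bounds must depend on $d$ and $r$, and that subgroups cannot be replaced by submonoids.

\subsection{Organisation of the paper}

Section \ref{words_section} collects what we need about periods of words. Section \ref{graphs_section} introduces graphs, systems and families. In Section \ref{cutting_section} we describe our main tool. A solution is cut into pieces, and the system splits into an \emph{outer} system, which governs the order of the pieces, and an \emph{inner} system, which governs their labels. Replacing subwords of a solution by letters is an idea familiar from the work of Plandowski--Rytter \cite{pr} and Je\.z \cite{jez}. In Section \ref{short_section} we treat systems in which all the given words are built from short periods. In Section \ref{main_section} we choose the cuts so that the outer system is of this kind and the inner system is simpler than the one we started with. The measure of simplicity comes from the counting of tracks in a $2$-complex, as in Dunwoody \cite{dunwoody} and Delzant \cite{delzant}. Section \ref{applications_section} contains the applications.

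\section{Periods of words}
\label{words_section}

We identify elements of a free group $F = F(\Sigma)$ with reduced words. A \emph{concatenation} is a product without cancellation. A positive integer $p$ is a \emph{period} of a word $z$ if any two letters of $z$ at distance $p$ are equal, and $\per(z)$ denotes the least period. Passing to a subword does not increase $\per$. Two occurrences of $z$ in a word begin at least $\per(z)$ apart.

We use two classical results. The first is due to Fine and Wilf \cite{finewilf}.

\begin{theorem}
\label{fine_wilf}
A word with periods $p$ and $q$ and length at least $p + q - \gcd(p, q)$ has period $\gcd(p, q)$.
\end{theorem}

In particular, a subword of $z$ of length at least $2\per(z)$ has the same least period as $z$. The second result is the critical factorisation theorem of C\'esari--Vincent and Duval; see \cite[Chapter 8]{lothaire}. Two words are \emph{prefix comparable} if one is a prefix of the other, and \emph{suffix comparable} if one is a suffix of the other.

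\begin{theorem}
\label{critical}
Every non-empty word $z$ is a concatenation $z_1z_2$, with $z_2$ non-empty, such that every non-empty word that is suffix comparable with $z_1$ and prefix comparable with $z_2$ has length at least $\per(z)$.
\end{theorem}

We will measure words in a way that ignores repetitions of short words.

\begin{definition}
For an integer $\epsilon\geq 1$, the \emph{$\epsilon$-norm} $\norm{y}_{\epsilon}$ is the least $t$ such that $y$ is a concatenation of $t$ words of least period at most $\epsilon$.
\end{definition}

The norm is invariant under inversion, does not increase on passing to subwords, and satisfies $\norm{yy'}_{\epsilon}\leq \norm{y}_{\epsilon} + \norm{y'}_{\epsilon}$.

\begin{lemma}
\label{norm}
Suppose that $\per(z)>\epsilon$. Then:
\begin{enumerate}
\item $\abs{z}< 2\norm{z}_{\epsilon}\per(z)$,
\item $z$ has at most $2\norm{z}_{\epsilon}\norm{y}_{\epsilon}$ occurrences in any word $y$.
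\end{enumerate}
\end{lemma}

\begin{proof}
A subword of $z$ of length $2\per(z)$ has least period greater than $\epsilon$. It therefore contains in its interior a point where two factors of an optimal factorisation of $z$ meet. There are $\norm{z}_{\epsilon} - 1$ such points, which gives (1). Similarly, each occurrence of $z$ in $y$ contains one of fewer than $\norm{y}_{\epsilon}$ points in its interior. By (1), each point is interior to at most $2\norm{z}_{\epsilon}$ occurrences.
\end{proof}

\section{Graphs, systems and families}
\label{graphs_section}

\subsection{Graphs}

All our graphs $\Gamma$ are finite and immersed in the rose with edge set $\Sigma$, as in \cite{stallings}. They need not be connected. If $g\in F$ labels a path from $v$ to $v'$, we say that $g$ can be \emph{read from} $v$ and write $v\cdot g = v'$. Put
\[
\Gamma(v, v') = \{g\in F \mid v\cdot g = v'\}.
\]
This set is empty or a coset of the subgroup $\Gamma(v, v)$, and $\Gamma(v, v')\Gamma(v', v'')\subset \Gamma(v, v'')$.

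An \emph{arc} is a non-trivial path without repeated edges whose interior vertices have degree two. Each graph comes with a partition of its edges into arcs. If there are $m$ arcs, then each $\Gamma(v, v)$ has rank at most $m$. Conversely, a subgroup of rank $r$ is of the form $\Gamma(v, v)$ for a graph with at most $3r$ arcs. The least period of an arc is that of its label.

The next lemma plays the role here that the cyclic shift theorem plays in \cite[Section 2]{linton}.

\begin{lemma}
\label{lifts}
Let $\Gamma$ have $m$ arcs, let $z\neq 1$ and let $\delta\geq 0$. Among the vertices within distance $\delta$ of an end of an arc, there are at most
\[
4m\left(\frac{\delta + \abs{z}}{\per(z)} + 1\right)
\]
from which $z$ can be read.
\end{lemma}

\begin{proof}
Write $z = z_1z_2$ as in Theorem \ref{critical}. A path labelled $z$ is determined by the oriented edge on which it reads the first letter of $z_2$. Suppose that two such edges lie in the same arc and point in the same direction. Let $y$ label the part of the arc from the origin of the first to the origin of the second. Following the first path forwards shows that $y$ is prefix comparable with $z_2$. Following the second backwards shows that $y$ is suffix comparable with $z_1$. Hence $\abs{y}\geq \per(z)$. There are $2m$ oriented arcs, and each origin in question is within $\delta + \abs{z}$ of one of the two ends of its arc.
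\end{proof}

\subsection{Systems}

A \emph{system} $\cS$ over $F$ consists of a finite set $X$ of unknowns, a graph $\Gamma$, finitely many \emph{equations}
\[
x_1c_1\cdots x_tc_t = 1 \qquad (t\geq 1,\ x_i\in X^{\pm1},\ c_i\in F),
\]
and finitely many \emph{constraints} $x\in \Gamma(v, v')$ with $x\in X$. An unknown may have several constraints or none. The $c_i$ are the \emph{coefficients}, and the set of solutions is $\sol(\cS)\subset F^X$. The \emph{size} of $\cS$ is the sum of its degree and the numbers of unknowns, constraints and arcs. It does not involve the length of any word.

A vertex of $\Gamma$ is \emph{special} if it is an end of an arc or is named in a constraint. By subdividing arcs, we may apply Lemma \ref{lifts} to the vertices near special vertices.

\subsection{Families}

Let $G$ be a group. A \emph{line} in $G^k$ is a map $\Z\to G^k$ each of whose coordinates has the form
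\[
n\mapsto g_0z_1^ng_1\cdots z_t^ng_t \qquad (t\geq 0,\ g_i, z_i\in G).
\]
A set $Y\subset G^k$ is \emph{line-closed} if its preimage under each line is finite or all of $\Z$. Intersections and finite unions of line-closed sets are line-closed. The word \emph{open} will always refer to the product of the profinite topologies.

\begin{definition}
\label{family}
A non-empty set $D\subset G^k$ is a \emph{family} if the following holds. Whenever $O$ is an open set meeting $D$, and $D\cap O$ is covered by finitely many line-closed sets, one of these sets contains $D$.
\end{definition}

Call a map \emph{regular} if it is profinitely continuous and sends lines to lines. Preimages of line-closed sets under regular maps are line-closed. Homomorphisms and word maps, with coefficients allowed, are regular.

\begin{lemma}
\label{families}
The following are families:
\begin{enumerate}
\item the image of a line,
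\item a non-empty intersection of a family with an open set,
\item a directed union of families,
\item the image of a family under a regular map,
\item the image of a map $\Phi$ defined on a product $D\times D'$ of families, if fixing either variable always gives the restriction of a regular map,
\item a coset of a subgroup of $G^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lines are profinitely continuous and non-empty open subsets of $\Z$ are infinite, which gives (1). Statements (2), (3) and (4) follow from the definition.

For (5), suppose that $\Phi(a, b)\in O$ and that line-closed sets $Y_1, \ldots, Y_s$ cover $\Phi(D\times D')\cap O$. The set $D_i = \{a'\in D \mid \Phi(a', D')\subset Y_i\}$ is the intersection of $D$ with a line-closed set. As $D'$ is a family, every $a'\in D$ with $\Phi(a', b)\in O$ lies in some $D_i$. As $D$ is a family, $D = D_i$ for some $i$.

A coset is a directed union of sets $g\langle z_1\rangle\cdots\langle z_t\rangle$, so (6) follows from (1), (3) and (5).
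\end{proof}

The next lemma is a form of the standard big powers property.

\begin{lemma}
\label{closed}
Zariski closed subsets of $F^k$ are line-closed. So are conjugacy classes in $F$, and so is the union of the conjugates of a maximal cyclic subgroup.
\end{lemma}

\begin{proof}
Write a line in $F$ as $g_0z_1^ng_1\cdots z_t^ng_t$ with $t$ minimal. Then $z_i\neq 1$. Moreover $z_i$ does not commute with $g_iz_{i+1}g_i^{-1}$, as otherwise two powers could be merged. The axes of these two elements in the Cayley tree have finite overlap, so the cancellation in the product is bounded independently of $n$. Thus a line is constant or its length tends to infinity with $\abs{n}$. Hence $\{1\}$ is line-closed, and so are its preimages under word maps.

For the other statements we may replace the line by any line whose values are conjugate to its own. So take $g_0 = 1$ and $t$ minimal among these. If $t = 0$ there is nothing to prove. If $t = 1$ and $g_1$ commutes with $z_1$, then the values are pairwise non-conjugate and lie in one maximal cyclic subgroup, and both statements follow. Otherwise the non-commutation above holds for all $i$ modulo $t$. As $\abs{n}$ grows, the axis of the value then has arbitrarily long overlaps with the two distinct axes of $z_1$ and $g_1z_2g_1^{-1}$. For large $\abs{n}$, Theorem \ref{fine_wilf} prevents the value from being conjugate into any given cyclic subgroup.
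\end{proof}

So a family in $F^k$ is Zariski irreducible, and a finite family is a point.

We need one result from the theory of equations, namely the existence of Makanin--Razborov diagrams with coefficients. See \cite{razborov,km98} and \cite[Section 8]{sela1}, and \cite{bf} for an account of the coefficient-free case. An \emph{$F$-group} is a group with a given homomorphism from $F$, and an \emph{$F$-homomorphism} is one that commutes with these.

\begin{theorem}
\label{mr}
Let $F$ be a non-abelian free group of finite rank and $L_0$ a finitely generated $F$-group. The set of $F$-homomorphisms $L_0\to F$ is a finite union of sets of the form
\[
\{\psi\circ q_t\circ\alpha_{t-1}\circ q_{t-1}\circ\cdots\circ\alpha_1\circ q_1\}.
\]
Here the $q_i\colon L_{i-1}\to L_i$ are fixed $F$-homomorphisms of finitely generated groups, $L_t = F*F'$ with $F'$ free, $\psi$ ranges over all $F$-homomorphisms $L_t\to F$, and $\alpha_i$ ranges over a group of $F$-automorphisms of $L_i$ generated by Dehn twists and transvections of abelian vertex groups.
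\end{theorem}

With some conventions the modular group contains the last group as a subgroup of finite index; one then absorbs coset representatives into the $q_i$. All we use about the generators $\alpha$ is that $n\mapsto \alpha^n(g)$ is a line for each $g\in L_i$.

\begin{corollary}
\label{unconstrained}
The solution set of a system without constraints over a free group of finite rank is a finite union of families.
\end{corollary}

\begin{proof}
If $F$ is cyclic, the solution set is empty or a coset. Otherwise apply Theorem \ref{mr}, identifying homomorphisms with the images of generators. The maps $\psi$ form a family. If $D$ is a family of homomorphisms from $L_i$ and $\alpha$ is one of the generators, then $D\circ\langle\alpha\rangle$ is a family by Lemma \ref{families}(5). Taking a directed union, so is the composition of $D$ with the whole group. Finally, precomposition with $q_i$ is a word map.
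\end{proof}

\section{Cutting a solution}
\label{cutting_section}

Fix a system $\cS$ and a solution $\bx$. We assume that each unknown occurs in an equation, adding $xx^{-1} = 1$ if necessary.

\subsection{Marks and regions}

The \emph{text} of $\bx$ is a disjoint union of labelled segments, one spelling the value of each unknown and one spelling each coefficient. The \emph{terms} of an equation $x_1c_1\cdots x_tc_t = 1$ are its $2t$ factors. Since the equation holds, there is a finite labelled tree with a closed walk that crosses each edge once in each direction and spells the terms in turn. Fix such a \emph{cancellation tree} for each equation.

Each term is reduced, so it follows an embedded path. If two terms share an edge, their common edges form a segment, which we call a \emph{band}. Each edge lies in exactly one band, and the interior vertices of a band have degree two.

A \emph{marking} is a set of interior vertices of the segments of the text, called \emph{marks}. They cut the text into \emph{pieces}. Each term carries a copy of the marks and pieces of its segment. A mark on a term is \emph{good} if it is interior to a band and coincides with a mark on the other term of that band. Otherwise it is \emph{bad}.

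Cutting the cancellation trees at the good marks gives subtrees, called \emph{regions}. The part of a term in a region is a union of consecutive pieces. A region is \emph{plain} if it is a subsegment of a band, bounded by good marks and containing no bad mark. It then carries two pieces, which have the same label when oriented alike. A \emph{strip} is a maximal union of consecutive plain regions. A region that is not plain is a \emph{junction}. The product of the labels of the pieces in a junction, taken in the order of the walk, is trivial. This is the \emph{relation} of the junction.

Identifying the two pieces of each plain region generates an equivalence relation on oriented pieces. Its classes are the \emph{plain classes}.

\begin{definition}
A \emph{lettering} assigns to each oriented piece a \emph{letter}, from a new alphabet with formal inverses, so that:
\begin{enumerate}
\item reversing a piece inverts its letter,
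\item pieces in the same plain class have the same letter,
\item pieces with the same letter have the same label.
\end{enumerate}
Some letters, including all those in coefficients, are declared \emph{constant}. Any other letter is \emph{variable} if it appears in a junction and \emph{hidden} if not. We write $\tilde{c}$ for the sequence of letters of a coefficient $c$.
\end{definition}

Each constraint on an unknown maps its segment to a path in $\Gamma$. The \emph{type} of a letter is the set of pairs $(v, v')$ such that one of these maps sends a piece with that letter to a path from $v$ to $v'$. We allow the type of a constant letter with label $g$ to be enlarged by further pairs $(v, v\cdot g)$.

\subsection{The inner and outer systems}

The \emph{inner system} is a system over $F$ with graph $\Gamma$. Its unknowns are the variable letters. Its equations are the relations of the junctions that contain a variable letter, with the constant letters replaced by their labels. Its constraints are $u\in\Gamma(v, v')$ for each pair $(v, v')$ in the type of $u$. The labels of the variable letters form a solution $\bu_0$.

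We will sometimes use a refinement. Cut each junction into \emph{parts} at all marks and ends of bands. The \emph{subdivided system} has an additional unknown for each part. It has the same constraints, and its equations express each piece in a junction as the product of its parts. These equations imply those of the inner system, since a junction is a tree in which each part is crossed once in each direction.

To define the outer system, we first dispose of the hidden letters. If $\theta$ is the type of a hidden letter, then
\[
\bigcap_{(v, v')\in\theta}\Gamma(v, v')
\]
is a coset $H_{\theta}g_{\theta}$ containing its label. For $\theta = \emptyset$ this coset is $F$. Otherwise $\rk(H_{\theta})$ is bounded in terms of $\abs{\theta}$ and the number of arcs, by Hanna Neumann's inequality \cite{hneumann}. Adjoin new constant letters of type $\theta$ with labels $g_{\theta}$ and $hg_{\theta}$, where $h$ runs over a basis of $H_{\theta}$. We make these choices depend only on $\theta$.

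Let $\tilde{F}$ be the free group on the constant and variable letters. Let $\tilde{\Gamma}$ have an edge from $v$ to $v'$ labelled $u$ for each such letter $u$ and each pair $(v, v')$ in its type. We also include the vertices named in the constraints. Types are partial bijections, so $\tilde{\Gamma}$ is immersed.

The \emph{outer system} is a system over $\tilde{F}$ with graph $\tilde{\Gamma}$. It has an unknown $\tilde{x}$ for each $x\in X$ and an unknown for each strip. Each term of each equation of $\cS$ is a sequence of strips and of pieces in junctions. We impose the equation saying that the corresponding product equals $\tilde{x}^{\pm1}$ or $\tilde{c}$, as appropriate, omitting any equation with no unknowns. Each constraint $x\in\Gamma(v, v')$ gives a constraint $\tilde{x}\in\tilde{\Gamma}(v, v')$.

Given solutions $\tilde{\bx}$ of the outer system and $\bu$ of the inner system, define $\tilde{\bx}(\bu)\in F^X$ by substituting $\bu$ for the variable letters and labels for the constant letters.

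\begin{lemma}
\label{cutting}
Every $\tilde{\bx}(\bu)$ is a solution of $\cS$, and $\bx = \tilde{\bx}_0(\bu_0)$ for some solution $\tilde{\bx}_0$ of the outer system. If $D$ and $D'$ are families of solutions of the outer and inner systems, then $D(D')$ is a family.
\end{lemma}

\begin{proof}
An edge of $\tilde{\Gamma}$ from $v$ to $v'$ is sent to an element of $\Gamma(v, v')$, so the constraints hold. After substitution, the left side of an equation of $\cS$ is the product, along the walk, of the new values of the strips and of the pieces in junctions. The strips and junctions are arranged in a tree and the product around each is trivial. Deleting leaves one at a time shows that the whole product is trivial.

The sequences of letters along the unknowns and strips of $\bx$ satisfy the outer equations, whose coefficients contain no hidden letters. The label of a hidden letter of type $\theta$ is a word in the elements $(hg_{\theta})g_{\theta}^{-1}$ followed by $g_{\theta}$. Replace the hidden letter by the same word in the new letters. This word labels a path from $v$ to $v'$ in $\tilde{\Gamma}$ for each $(v, v')\in\theta$, so we obtain $\tilde{\bx}_0$.

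The last statement follows from Lemma \ref{families}(5).
\end{proof}

In what follows, \emph{bounded} means bounded in terms of the parameters of the statement being proved, which always include the size of $\cS$.

\begin{lemma}
\label{few_systems}
Suppose that a marking and lettering are chosen for each solution in some subset of $\sol(\cS)$, so that:
\begin{enumerate}
\item the number of bad marks is bounded,
\item there are boundedly many constant letters, and boundedly many possibilities for their labels and for the words $\tilde{c}$,
\item there is a fixed set $V'$ of boundedly many vertices such that each letter either has type contained in $V'\times V'$, or is constant with type independent of the solution.
\end{enumerate}
Then, up to renaming letters, boundedly many inner, subdivided and outer systems arise. The inner and subdivided systems have bounded size. The outer systems have bounded degree, and their coefficients are products of boundedly many letters and words $\tilde{c}^{\pm1}$.
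\end{lemma}

\begin{proof}
There are boundedly many bands, and each junction contains a bad mark or an end of a band. So the numbers of junctions, strips, parts and pieces in junctions are bounded. The systems are determined by the incidences among these, by the letters of the pieces in junctions, and by the data in (2) and (3).
\end{proof}

Thus, to cover the given solutions by boundedly many families of solutions, it suffices to do so for the solutions of each outer system and for the solutions $\bu_0$ of each inner system.

\section{The structure of $\sol(\cS)$ when periods are short}
\label{short_section}

We first add constraints to Corollary \ref{unconstrained}, without any uniformity.

\begin{proposition}
\label{fixed}
The solution set of a system over a free group of finite rank is a finite union of families.
\end{proposition}

\begin{proof}
For $a\in\Sigma^{\pm1}$, let $V(a)$ be the set of vertices from which $a$ can be read. We induct on $h = \max_a\abs{V(a)}$. If $h = 0$, each constraint is unsatisfiable or says that $x = 1$, and Corollary \ref{unconstrained} applies.

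Let $h\geq 1$. Define a graph $\Delta$ whose vertices are the sets of $h$ vertices of $\Gamma$, with an edge labelled $a$ from $V(a)$ to $V(a^{-1})$ whenever $\abs{V(a)} = h$. A path in $\Delta$ induces a bijection between the sets at its ends.

Given a solution, mark the vertex between consecutive edges labelled $a$ and $b$ whenever
\[
\abs{V(a^{-1})\cap V(b)}<h.
\]
Each piece then spells a path in $\Delta$, or is a single edge whose label does not appear in $\Delta$. Every mark interior to a band is good. Take the plain classes as letters, the constant ones being those that meet coefficients. By Lemma \ref{few_systems}, finitely many systems arise.

Consider an outer system. If a piece ends at a mark, then the set $V(a^{-1})\cap V(b)$ at that end is the same throughout its plain class. So its type has fewer than $h$ elements. The only other letter with non-empty type is that of an unknown $x$ consisting of a single piece. This letter is variable and appears nowhere else in the text, and the outer equations set $\tilde{x}$ equal to it. The inner system already enforces the constraints on $x$, so we may delete them, and the edges with this label, from the outer system without affecting Lemma \ref{cutting}. The inductive hypothesis now applies to the outer system.

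Consider a subdivided system. Hold fixed each unknown whose label does not spell a path in $\Delta$. Let each other unknown range over the labels of paths in $\Delta$ that have the same ends and induce the same bijection as its own label. There are finitely many possibilities for these restrictions, and they imply the constraints. After choosing spanning trees, the equations become independent systems over the fundamental groups of the components of $\Delta$. The conditions on bijections are open. By Corollary \ref{unconstrained} and Lemma \ref{families}, the restricted solutions form finitely many families. Lemma \ref{cutting} completes the proof.
\end{proof}

\begin{proposition}
\label{short}
Let $\cS$ be a system of size at most $n$ over any free group. Suppose that each arc has least period at most $p$ and each coefficient $c$ satisfies $\norm{c}_p\leq p$. Then $\sol(\cS)$ is a union of a number of families bounded in terms of $n$ and $p$.
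\end{proposition}

\begin{proof}
The generators that appear in $\Gamma$ or in a coefficient span a free factor $F_0$ of bounded rank. For any solution $\bx$, we have $\langle F_0, \bx\rangle = F_0*H$ with $H$ free of rank at most $n$. So the solutions are exactly the images of the solutions in $F_0*F_n$ under the homomorphisms to $F$ that fix $F_0$. By Lemma \ref{families}(5), we may assume that $F$ has bounded rank.

Mark each interior vertex of the text, unless it is the midpoint of a subsegment of length $2p$ and least period at most $p$. By Theorem \ref{fine_wilf}, every piece has least period at most $p$. Take letters as in the previous proof. Bad marks lie within $p$ of an end of a band. Each coefficient contains boundedly many marks. Under a constraint, each mark maps within $p$ of a special vertex. So Lemma \ref{few_systems} applies.

The outer systems have boundedly many letters, vertices, unknowns and constraints, and their equations have bounded total length. Up to renaming, they belong to a finite list depending only on $n$ and $p$. By Proposition \ref{fixed}, their solutions form boundedly many families.

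Consider a subdivided system. The label of each unknown has the form $w^aw'$, where $\abs{w}\leq p$ is its least period and $w'$ is a proper prefix of $w$. If the label has length less than $2p$, hold it fixed. Otherwise let $a$ range over $\Z$. There are boundedly many possibilities for these restrictions.

Each equation expresses a piece as a concatenation of parts. A part of length at least $2p$ has the same least period as the piece. So adding $t$ to its exponent multiplies the product on the left by $w^t$, where $w$ is the first period of the piece. Hence the equations are linear in the exponents. Each constraint confines one exponent to a coset in $\Z$. The restricted solutions therefore form a coset of a subgroup of a power of $F$, which is a family. Now apply Lemma \ref{cutting}.
\end{proof}

\section{The structure of $\sol(\cS)$ in general}
\label{main_section}

The aim of this section is to prove the following.

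\begin{theorem}
\label{main}
The solution set of a system of size at most $n$ over a free group is a union of a number of families bounded in terms of $n$.
\end{theorem}

\subsection{Triangular systems}

An equation with one, two or three occurrences of unknowns is a \emph{monogon}, \emph{bigon} or \emph{triangle}. A system is \emph{triangular} if it has no other equations. Any system can be made triangular by repeatedly replacing $x_1c_1x_2c_2$ with a new unknown. This does not change the graph and keeps the size bounded. So it suffices to treat triangular systems.

An unknown is \emph{essential} if it occurs in a triangle, or is joined by a chain of bigons to one that does. The \emph{ends} of an unknown $x$ are the symbols $x$ and $x^{-1}$, thought of as its start and its finish. In an equation $x_1c_1\cdots x_tc_t = 1$, the \emph{corner} $c_i$ joins the end $x_i^{-1}$ to the end $x_{i+1}$, with indices modulo $t$. Let $\nu$ be the number of classes of ends of essential unknowns under the equivalence relation that the corners generate. If there are $N$ triangles then $\nu\leq 3N$, as each class involves a corner of a triangle.

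\begin{definition}
The \emph{complexity} of a triangular system with $m$ arcs is the triple $(m, N, 3N - \nu)$, ordered lexicographically.
\end{definition}

We prove Theorem \ref{main} by induction on complexity, for all sizes at once. Only finitely many complexities occur for each size. We may therefore assume that the solutions of any triangular system of bounded size and smaller complexity form boundedly many families.

\begin{lemma}
\label{normalise}
Let $\cS$ be a triangular system with a solution.
\begin{enumerate}
\item If an essential unknown occurs in a monogon, then $\sol(\cS)$ is the image under a word map of the solution set of a triangular system with the same graph, no larger size and fewer triangles.
\item If $\cS'$ is the subsystem on the essential unknowns, then $\sol(\cS) = \sol(\cS')\times D$ for a family $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
An unknown in a monogon has only one possible value. Substituting it turns the adjacent bigons into monogons. Continuing, we eventually substitute into a triangle. This proves (1).

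No equation involves both essential and inessential unknowns. In a class of inessential unknowns joined by bigons, each can be written as $gx^{\pm1}g'$ in terms of one of them, $x$. Every remaining condition is a constraint or has one of the forms $x = c$, $xcx = c'$ and $xcx^{-1} = c'$. Each defines a coset, since square roots in $F$ are unique. So $x$ ranges over a coset, and (2) follows from Lemma \ref{families}.
\end{proof}

For the rest of the section, $\cS$ is a triangular system of size at most $n$ with no monogons, in which every unknown is essential. Put
\[
M = 100^{30n + 2}.
\]
Let $\tau$ be the maximum of the least periods of the arcs, with $\tau = 1$ if there are none. The \emph{scale} of $\cS$ is the least integer $\sigma\geq\tau$ such that $\norm{c}_{\sigma}\leq M$ for every coefficient $c$.

A \emph{shift} of $\cS$ substitutes $x = gx'g'$ for each unknown $x$, where $g, g'\in F$ depend on $x$. We require that $v\cdot g$ and $v'\cdot g'^{-1}$ be defined for each constraint $x\in\Gamma(v, v')$. That constraint is then equivalent to $x'\in\Gamma(v\cdot g, v'\cdot g'^{-1})$. The elements $g$ and $g'$ are absorbed into the coefficients. A shift preserves size and complexity, and changes the solution set by an invertible word map. A composition of shifts is a shift. So we may assume:
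\begin{equation}
\label{minimal}
\text{no shift of $\cS$ has smaller scale than $\cS$.}
\end{equation}

\subsection{Removing an arc}

\begin{proposition}
\label{remove_arc}
If $\sigma = \tau$, then $\sol(\cS)$ is a union of boundedly many families.
\end{proposition}

\begin{proof}
If there are no arcs, apply Proposition \ref{short} with $p = M$. Otherwise let $e$ be an arc of least period $\tau$. Let $z$ and $w$ be the prefixes of its label of lengths $\min\{\abs{e}, 2\tau\}$ and $\tau$. Then $\per(z) = \tau$ and $w$ is not a proper power.

Given a solution, mark each interior vertex of the text from which $z$ can be read in either direction. A piece labelled $w^{\pm1}$, or with the same label as an oriented piece of a coefficient, has its label as a constant letter. Any other piece has its plain class as a letter.

We make the following observation. Suppose that a mark is the midpoint of a subsegment of length $6\tau$ and least period at most $\tau$. This subsegment contains $z$, so it is labelled $w^{\pm6}$. Now $w$ equals none of its proper cyclic shifts and is not conjugate to $w^{-1}$. Hence both pieces at the mark are labelled $w^{\pm1}$.

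As $\norm{c}_{\tau}\leq M$, the observation applies to all but boundedly many marks in a coefficient $c$. So $\tilde{c}$ is a product of boundedly many powers of letters. Bad marks lie within $2\tau$ of an end of a band, so there are boundedly many.

Let $W$ consist of the special vertices and those from which $z$ can be read. Let $V'\subset W$ consist of those within $3\tau$ of a special vertex. By Lemma \ref{lifts}, $\abs{V'}$ is bounded. By the observation, every letter other than $w^{\pm1}$ has type contained in $V'\times V'$. Enlarge the type of $w$ to all pairs $(v, v\cdot w)$ in $W\times W$. Then Lemma \ref{few_systems} applies.

In $\tilde{\Gamma}$, each vertex of $W - V'$ meets one incoming and one outgoing edge, both labelled $w$, and following these edges leads to $V'$. So $\tilde{\Gamma}$ is a union of boundedly many arcs of period one. By Proposition \ref{short}, the solutions of each outer system form boundedly many families.

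Finally, consider a constraint $u\in\Gamma(v, v')$ of the inner system and the path from $v$ spelling the label of $u$. A complete traversal of $e$ gives an occurrence of $z$ starting at one of its ends. A piece has no interior marks, so every traversal of $e$, complete or not, is at the beginning or the end of the path. Hence $u = gu'g'$, where $g$ and $g'$ label possibly trivial subpaths of $e^{\pm1}$ with ends in $V'$, and $u'$ labels a path avoiding the edges of $e$. There are boundedly many possibilities for these subpaths.

Replace each constraint by the equation $u = gu'g'$ and a constraint on the new unknown $u'$ in the graph with the edges of $e$ deleted. The result has bounded size and one arc fewer. Its solutions restrict to solutions of the inner system, among them $\bu_0$. After making it triangular, we conclude by induction and Lemma \ref{cutting}.
\end{proof}

\subsection{Markers}

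From now on $\sigma>\tau$. Put $\epsilon = \sigma - 1\geq\tau$ and write $\norm{\cdot}$ for $\norm{\cdot}_{\epsilon}$. Call a word \emph{known} if it is a subword of a coefficient or of the inverse of a coefficient.

Fix a solution and its cancellation trees. An equation has at most six terms. So each term is divided into at most five bands, and there are at most $30n$ ends of bands in all. At each end of a band, consider the longest initial segment of the band with known label. By the pigeonhole principle there is an $R = 100^j$, with $1\leq j\leq 30n + 1$, such that
\begin{equation}
\label{gap}
\text{none of these initial segments has norm in $[R/5, 3R]$.}
\end{equation}
There are boundedly many choices for $R$, so we may fix $R$ and consider only the solutions that satisfy \eqref{gap}.

Write each coefficient as a concatenation of at most $M$ factors of least period at most $\sigma$. Divide each factor of least period exactly $\sigma$ into periods and a shorter remainder. Call the resulting subwords, and the undivided factors, \emph{cells}. Each cell has norm at most two.

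Start at an end of a cell and move along the coefficient in either direction. Let $z'$ label the shortest run of cells of norm at least $R$, and let $z''$ label the shortest run after it of norm at least $R$. If both exist, we call $(z', z'')$ a \emph{marker}. Note that
\[
R\leq\norm{z'}, \norm{z''}\leq R + 1.
\]
By Lemma \ref{norm}(1), a marker covers fewer than $4R + 4$ periods of any divided factor. So all markers that start deep inside one such factor, in one direction, are equal. Hence there are boundedly many markers.

Mark a vertex of the text if, for some marker and some orientation, it is preceded by $z'$ and followed by $z''$. The subsegment labelled $z'z''$ is a \emph{context} of the mark. By Lemma \ref{norm}(2), a subsegment of bounded norm contains boundedly many marks. A mark on a term is good if it has a context inside a band.

\begin{lemma}
\label{contains_marker}
A known word $y$ with $\norm{y}>3R$ has a prefix $y_0z'z''$, where $\norm{y_0}\leq 2$ and $(z', z'')$ is a marker.
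\end{lemma}

\begin{proof}
Locate $y$ in a coefficient and let $y_0$ lead to the first end of a cell. What follows has norm greater than $3R - 2$, so a marker starts there. Since $\norm{y_0z'z''}\leq 2R + 4<\norm{y}$, it ends inside $y$.
\end{proof}

Say that two marks are \emph{linked} if they have contexts whose intersection has least period greater than $\epsilon$.

\begin{lemma}
\label{linked}
There is a set $K\subset F$ of bounded size, independent of the solution, that contains the label of every oriented piece lying in a coefficient or between two linked marks.
\end{lemma}

\begin{proof}
Suppose that two contexts have an intersection of least period greater than $\epsilon$. This intersection begins at the left end of one of them. The shortest initial segment of that context with least period greater than $\epsilon$ then lies in the other. By Lemma \ref{norm}(2), there are boundedly many possibilities for their relative position. So the labels of the segments joining linked marks lie in a set $K_1$ of bounded size, depending only on the markers.

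A mark $\mu'$ lying in a context of a mark $\mu$ is linked to $\mu$, because the two contexts have half of one of them in common. If a piece lies between two linked marks, each of its ends lies in a context of one of them. So its label is in $K_1K_1K_1$.

It remains to consider a coefficient $c$. Its marks do not depend on the solution, and each cell contains boundedly many. Inside a divided factor, more than $4R + 5$ periods from its ends, the marks repeat with period $\sigma$ and every cell contains one. So the pieces of $c$ have boundedly many labels.
\end{proof}

We take $K$ to be closed under inversion. A piece with label in $K$ has its label as a constant letter. Call any other piece \emph{free}, and give it its plain class as a letter.

\begin{lemma}
\label{outer_bounded}
The hypotheses of Lemma \ref{few_systems} hold, and the solutions of each outer system form boundedly many families.
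\end{lemma}

\begin{proof}
A context of a bad mark contains an end of a band, so there are boundedly many bad marks. By the end of the previous proof, each $\tilde{c}$ is a concatenation of boundedly many words of bounded period. For each marker, $\per(z'z'')>\epsilon\geq\tau$, so no path labelled $z'z''$ lies in a single arc. By Lemmas \ref{norm}(1) and \ref{lifts}, there are boundedly many such paths in $\Gamma$. So the marks map to a fixed set of boundedly many vertices, and $\tilde{\Gamma}$ has boundedly many edges. Now apply Proposition \ref{short}.
\end{proof}

The reason for our choice of $R$ is the next lemma.

\begin{lemma}
\label{one_free}
In any region:
\begin{enumerate}
\item each term has at most one free piece,
\item if a term has a free piece, then its portions in the region before and after that piece each have norm at most $4R + 4$,
\item the portion of a coefficient has norm at most $15R$.
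\end{enumerate}
\end{lemma}

\begin{proof}
We claim that each bad mark is linked to a good mark on the same term. A context of the bad mark has norm at least $R$ and lies in no single band. So it meets one of the at most five bands of the term in a segment $I$ of norm at least $R/5$ that contains an end of that band. The label of $I$ is known. By \eqref{gap}, the band begins at this end with a known word of norm greater than $3R$. Lemma \ref{contains_marker} provides a context inside the band, and so a good mark. This context either lies in $I$, or meets it in a segment of norm at least $R/5 - 2\geq 2$. This proves the claim.

Suppose that a free piece is followed by another piece of the same term in the same region. The mark $\mu$ between them is bad, so it is linked to a good mark $\mu'$. The free piece does not lie between $\mu$ and $\mu'$, by Lemma \ref{linked}. So $\mu'$ comes after $\mu$, and the rest of the term in this region lies between them. It therefore contains no free piece and is covered by two contexts. The same argument applies in the other direction, proving (1) and (2).

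By Lemma \ref{contains_marker}, a subsegment of a band with known label and norm greater than $3R$ has a good mark in its interior. A coefficient meets at most five bands, so (3) follows.
\end{proof}

\subsection{The complexity of the inner system}

By Lemma \ref{one_free}(1), the inner system is triangular. Its triangles come from junctions that have a free piece from each of the three unknown terms of a triangle of $\cS$. Call such a junction \emph{central}. A cancellation tree has at most one central junction: two would be separated by a good mark, and only two terms pass through a good mark. So the inner system has at most $N$ triangles.

\begin{proposition}
\label{progress}
Suppose that the inner system has $N$ triangles and that none of its essential unknowns occurs in a monogon. Then it has more than $\nu$ classes of ends of essential unknowns.
\end{proposition}

\begin{proof}
Call a piece \emph{essential} if its letter is an essential unknown of the inner system. By hypothesis, each triangle of $\cS$ has a central junction. Any other region containing an essential piece contains exactly two, on different terms.

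Consider a triangle $x_1c_1x_2c_2x_3c_3 = 1$ and the stretch of its walk from the central free piece of $x_i$ to that of $x_{i+1}$. This stretch begins and ends in the central junction. So any other region that it enters is visited by no other part of the walk. Hence the essential pieces of $x_i$ after the central one are paired with those of $x_{i+1}$ before the central one. Two regions cannot be visited alternately, twice each, as the walk passes each good mark only twice. So the pairing reverses order: the $j^{\text{th}}$ essential piece from the finish of $x_i$ is paired with the $j^{\text{th}}$ from the start of $x_{i+1}$.

In the same way, the essential pieces of the two unknown terms of a bigon are paired in reverse order. Since every unknown of $\cS$ is essential, each contains at least one essential piece.

\smallskip
\emph{Some unknown contains two essential pieces.} Suppose not. Write each unknown as $x = gx'g'$, where $x'$ is its essential piece. The words $g$ and $g'$ define a shift of $\cS$. In each cancellation tree, the essential pieces lie in a single region. A coefficient of the shifted system is spelled by the walk from one of these pieces to the next. Excursions out of the region are closed walks in a tree and so contribute nothing. What remains consists of portions in the region of two unknown terms and of one coefficient. By Lemma \ref{one_free}, its norm is at most
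\[
(4R + 4) + 15R + (4R + 4)\leq M.
\]
So the shifted system has scale at most $\epsilon<\sigma$, contradicting \eqref{minimal}.

\smallskip
\emph{Counting ends.} An unknown with $t$ essential pieces has $t + 1$ complementary \emph{gaps}, possibly of length zero. Two are \emph{extreme}, and correspond to its ends. The pairings above also pair the gaps. In a triangle, the $j^{\text{th}}$ gap from the finish of $x_i$ is paired with the $j^{\text{th}}$ from the start of $x_{i+1}$, as far as the central pieces. In a bigon, all the gaps are paired in reverse order.

Consider the equivalence relation on gaps that these pairings generate. Extreme gaps are paired only with extreme gaps, exactly as the corners of $\cS$ prescribe. So they form $\nu$ classes. We have shown that some gap is not extreme, so there are more than $\nu$ classes in all.

Each end of an essential piece faces a gap, and every gap is faced by such an end. Corresponding ends of the two pieces in a plain region face paired gaps. So each end of an essential unknown of the inner system determines a class of gaps. Two ends joined by a corner of the inner system also face paired gaps. Thus the classes of ends of essential unknowns of the inner system map onto the classes of gaps.
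\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{remove_arc} we may assume that $\sigma>\tau$. By Lemma \ref{outer_bounded}, boundedly many inner and outer systems arise, and the solutions of each outer system form boundedly many families. Each inner system is triangular, has bounded size and has graph $\Gamma$. By Proposition \ref{progress}, either it has smaller complexity than $\cS$, or Lemma \ref{normalise}(1) reduces it to a system that does. So, by induction, its solutions form boundedly many families. Lemma \ref{cutting} completes the proof.
\end{proof}

\section{Subgroups of free groups}
\label{applications_section}

We can now prove the results stated in the introduction.

\begin{theorem}
\label{mordell_lang}
For all $d$ and $r$ there is a constant $C = C(d, r)$ with the following property. Let $F$ be a free group, let $V\subset F^k$ be defined by a system of degree at most $d$, and let each of $A_1, \ldots, A_k$ be either $F$ or a subgroup of rank at most $r$. Then $V\cap (A_1\times\cdots\times A_k)$ is a union of at most $C$ families. In particular, its Zariski closure has at most $C$ irreducible components, and it is either infinite or has at most $C$ elements.
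\end{theorem}

\begin{proof}
An unknown that occurs in no equation contributes a factor $A_i$, which is a family. So we may assume that $k\leq d$. Let $\Gamma$ be the disjoint union of the Stallings graphs of the $A_i\neq F$. It has at most $3rd$ arcs, so our set is the solution set of a system of size at most $3d + 3rd$. Now apply Theorem \ref{main} and Lemma \ref{closed}.
\end{proof}

\begin{theorem}
\label{counting}
Let $S = V\cap (A_1\times\cdots\times A_k)$ and $C$ be as in Theorem \ref{mordell_lang}. Let $O\subset F^k$ be any open set, let $\pi\colon F^k\to F^l$ be any word map, and put $E = \pi(S\cap O)$.
\begin{enumerate}
\item If $E$ is finite, then $\abs{E}\leq C$.
\item If $l = 1$ and $E$ lies in finitely many conjugacy classes, then it lies in at most $C$.
\item If $l = 1$ and $E$ is covered by finitely many conjugacy classes of maximal cyclic subgroups, then it is covered by at most $C$.
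\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{families}, $E$ is a union of at most $C$ families. In each case $E$ is covered by finitely many sets that are line-closed by Lemma \ref{closed}. Each family lies in one of them.
\end{proof}

\begin{corollary}
\label{existential}
Let $\varphi$ be an existential formula in the language of groups with constant symbols and unary predicates. For each $r$ there is a constant $C$ such that, whenever the constants are interpreted as elements of a free group and the predicates as subgroups of rank at most $r$, the set defined by $\varphi$ is infinite or has at most $C$ elements.
\end{corollary}

\begin{proof}
Using disjunctive normal form, it suffices to treat a projection of a conjunction of atomic formulas and their negations. Replace each condition $w\in A$ by $w = y$ and $y\in A$, with $y$ a new unknown. The negated conditions are open, since finitely generated subgroups are profinitely closed \cite{hall}. Now apply Theorem \ref{counting}(1).
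\end{proof}

\begin{corollary}
\label{factorisations}
Let $A_1, \ldots, A_k$ be subgroups of rank at most $r$ of a free group $F$. Each $g\in F$ has either infinitely many or at most $C(k, r)$ factorisations $g = a_1\cdots a_k$ with $a_i\in A_i$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{mordell_lang} to the equation $x_1\cdots x_kg^{-1} = 1$.
\end{proof}

The next statement is the theorem of Linton \cite{linton}, without his explicit bound. We include it to show how it fits into the general picture.

\begin{corollary}
\label{intersections}
For finitely generated subgroups $A, B$ of a free group $F$, the number of conjugacy classes of subgroups $A\cap B^g$ is bounded in terms of $\rk(A)$ and $\rk(B)$.
\end{corollary}

\begin{proof}
By \cite{wneumann}, finitely many double cosets $BgA$ give a non-trivial intersection, and boundedly many give a non-cyclic one. Let
\[
S = \{(a, b, g)\in A\times B\times F \mid a = g^{-1}bg\},
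\]
and let $O$ be the set where $a\neq 1$ and $A\cap B^g$ is cyclic. Double cosets are profinitely closed \cite{rz}, so $O$ is open. By Theorem \ref{counting}(3), the non-trivial cyclic intersections are conjugate into boundedly many maximal cyclic subgroups $Z$. Each is conjugate to a subgroup $(A^h\cap Z)\cap(B^{h'}\cap Z)$. By the $w$-cycles theorem \cite{helfer,louder}, there are at most $\rk(A)$ non-trivial subgroups $A^h\cap Z$ and at most $\rk(B)$ non-trivial subgroups $B^{h'}\cap Z$.
\end{proof}

We finish with two examples showing that the hypotheses are needed.

\begin{example}
\label{rank_needed}
Let $F$ have basis $a_1, \ldots, a_r, b_1, \ldots, b_r, t$ and put $u_i = a_ib_i$. Consider the equation $x_1x_2x_3 = t$ with
\[
A_1 = \langle a_1, \ldots, a_r\rangle, \qquad A_2 = \langle b_1, \ldots, b_r\rangle, \qquad A_3 = \langle u_1^{-1}t, \ldots, u_r^{-1}t\rangle.
\]
In any solution, $x_1x_2 = tx_3^{-1}$ is a word in the $u_i$ with exponent sum one. A reduced word of length $s\geq 1$ in the $u_i$ has at least $s + 1$ syllables in $A_1*A_2$. Hence $x_1x_2 = u_i$ for some $i$, and there are exactly $r$ solutions. So $C(3, r)\geq r$. Taking $j$ copies of the equation in disjoint unknowns gives $C(3j, r)\geq r^j$.
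\end{example}

\begin{example}
\label{monoid}
The equation $xy = a^n$ has exactly $n + 1$ solutions with $x$ and $y$ in the submonoid generated by $a$. So Theorem \ref{mordell_lang} fails for submonoids, and hence for constraints given by a fixed finite state automaton.
\end{example}

\end{document}
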